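# Chern classes of ample vector bundles need not contain positive currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an ample vector bundle $E$ of rank two on a smooth complex projective fourfold, and a smooth closed strictly strongly positive $(2,2)$-form $\Omega$ with rational algebraic class, such that $\int c_2(E)\wedge\Omega<0$. Thus $c_2(E)$ contains no positive current and is not pseudoeffective. This disproves Xiao's cohomological form of Griffiths' positivity conjecture for ample bundles and answers a question of Fulger and Lehmann. The class of $\Omega$ is not pseudoeffective either, so Demailly's strongly positive Hodge conjecture fails already in cohomology. We determine all dimensions, ranks and degrees in which these phenomena occur.

## 1. Introduction

Andersson's generalized Poincaré–Lelong formula [An] attaches to a nonzero holomorphic section of a Hermitian bundle $E$ of rank $r$ a closed current $M_r$, supported on the zero set, which represents $c_r(E)$. He shows that $M_r$ is positive when $E^*$ is Nakano seminegative. Behind this lies a question going back to Bott–Chern [BC] and Griffiths [Gr]: *does positivity of a vector bundle force its Chern classes to have positive representatives?* We answer this question for ample bundles.

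### Terminology

A $(p,p)$-form on a complex vector space is *strongly positive* if it is a nonnegative combination of forms
$$i\alpha_1\wedge\bar\alpha_1\wedge\dots\wedge i\alpha_p\wedge\bar\alpha_p,$$
with the $\alpha_j$ of type $(1,0)$. For a smooth form $\Omega$ on a manifold, we write $\Omega\gg0$ if $\Omega$ lies in the interior of this cone at every point.

A current is *positive* if it is nonnegative on strongly positive test forms. This is the weakest of the standard notions. It includes weakly positive smooth forms and effective cycles.

A *rational algebraic class* is the cohomology class of an algebraic cycle with rational coefficients. It is *pseudoeffective* if its numerical class is a limit of classes of effective cycles with real coefficients.

### Previous results

If $E$ is ample and $k\le\operatorname{rk}E$, then
$$\int_Zc_k(E)>0\qquad\text{for every irreducible subvariety $Z$ of dimension $k$.}\tag{1}$$
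This is due to Bloch and Gieseker [BG]. Fulton and Lazarsfeld [FL] extended it to all Schur classes.

Positive representatives are known to exist under curvature hypotheses. All Schur forms are positive under Nakano or dual Nakano positivity [BC, Fi]. Under Griffiths positivity, the second Chern form [Gr, Fa] and the third Chern form [Wa] are weakly positive.

Two conjectures of Griffiths about metrics were disproved in 2026. Du–Xie [DX] and OpenAI [OA] found ample bundles on surfaces with no Griffiths positive metric. Du [Du] found Griffiths positive metrics on $\mathcal O_{\mathbb P^r}(1)^{\oplus r}$, $r\ge9$, whose top Chern form is negative somewhere. In all these examples the Chern *classes* still have positive representatives. The following questions about classes remained.

1. **Does every Chern class of an ample bundle contain a positive form?** Xiao conjectured this for all Schur classes [Xi, Conjecture 1.4], and proved it in bidegree $(n-1,n-1)$ on $n$-folds.

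2. **Are the Chern classes of an ample bundle pseudoeffective?** See Fulger and Lehmann [FuLe, Question 6.6], who single out $c_2$ on fourfolds as the first unknown case.

3. **Is an algebraic class containing a strongly positive form pseudoeffective?** This would follow from Demailly's strongly positive Hodge conjecture [D1], which predicts that strongly positive closed currents with rational class are limits of effective cycles. Babaee and Huh [BH] disproved that conjecture with a singular current, but their obstruction concerns the current and not its class. On powers of an elliptic curve with complex multiplication the answer is yes [DELV]. I know of no earlier counterexample.

### New results

A single example answers all three questions negatively.

**Theorem A.** *There exist a smooth complex projective fourfold $X$, an ample vector bundle $E$ of rank two on $X$, and a smooth closed $(2,2)$-form $\Omega\gg0$ with rational algebraic class, such that*
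$$\int_Xc_2(E)\wedge\Omega<0 .$$
*Consequently:*

1. *$c_2(E)$ contains no closed positive current and is not pseudoeffective;*
2. *the class of $\Omega$ is not pseudoeffective.*

The first consequence holds because $\Omega$ pairs nonnegatively with positive currents, and in particular with effective cycles. The second follows from (1).

Dimension four is the smallest possible, and we obtain a complete classification.

**Theorem B.** *Fix integers $n,r,k$ with $1\le k\le\min(n,r)$. The following are equivalent.*

- (a) *For every ample bundle $E$ of rank $r$ on a smooth projective $n$-fold, $c_k(E)$ contains a closed positive current.*
- (b) *For every such $E$, $c_k(E)$ contains a smooth closed form $\gg0$.*
- (c) *For every such $E$, $c_k(E)$ is pseudoeffective.*
- (d) *On every smooth projective $n$-fold, every rational algebraic class containing a smooth closed $(k,k)$-form $\gg0$ is pseudoeffective.*
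- (e) *$k\in\{1,n-1,n\}$.*

Section 7 gives further consequences, including the failure of Andersson's positivity theorem for ample bundles.

### The idea

On the Grassmannian of lines in $\mathbb P^3$, the dual tautological bundle satisfies $c_2\cdot(c_1^2-c_2)=0$. Here $c_1^2-c_2$ is the class of the surface of lines through a point.

We replace the lines by a compact four-dimensional family of degree two maps $\mathbb P^1\to\mathbb P^3$. The same relation holds (compare [Pa]), but the infinitesimal geometry changes. A member of the family lies on a one-parameter family of these surfaces, and their tangent planes trace out a curve in $\mathbb P(\bigwedge^2T)=\mathbb P^5$. For lines this curve spans only a plane. For a general family of conics it spans $\mathbb P^5$.

The average of the surfaces is therefore $\gg0$ at a general point. We show that it can be made $\gg0$ everywhere without changing its class. Since this class is orthogonal to $c_2$, a small perturbation gives Theorem A.

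The idea of relating the tangent planes of a moving subvariety to the positivity of its class comes from Voisin [Vo]. The compact family exists because passing to dual quadrics contracts the locus of line pairs. This is classical; see [CHS, CCM] for modern accounts.

## 2. A criterion for strictly positive representatives

We use the following standard facts [D2, Chapter III, §1]. Strong positivity is preserved by products, holomorphic pullbacks, and fibre integration along proper holomorphic submersions. Strongly positive $(p,p)$-forms span all $(p,p)$-forms, and $\omega^p\gg0$ for a Kähler form $\omega$. Positive currents have measure coefficients.

**Proposition 2.1.** *Let $X$ be a smooth projective variety, let $1\le p\le\dim X$, and let $\sigma$ be a smooth strongly positive $(p,p)$-form on $X$. Suppose that every irreducible subvariety $Z\subseteq X$ of dimension at least $p$ has a nonempty Zariski open subset $Z^0\subseteq Z_{\rm reg}$ with $\sigma|_{Z^0}\gg0$. Then there is a smooth real $(p-1,p-1)$-form $u$ with $\sigma+i\partial\bar\partial u\gg0$ on $X$.*

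The proof combines the duality method of Sullivan and Harvey–Lawson [Su, HL] with a support argument in the spirit of [AB].

*Proof.* Suppose there is no such $u$. The forms $\gg0$ make up a nonempty open convex cone in the space of smooth real $(p,p)$-forms. This cone is disjoint from the affine subspace $\{\sigma+i\partial\bar\partial u\}$. By Hahn–Banach there is a real current $T\ne0$ which is nonnegative on the cone and nonpositive on the affine subspace.

It follows that $T$ is positive, that $T(i\partial\bar\partial u)=0$ for all $u$, and that $T(\sigma)\le0$. For a smooth function $0\le\chi\le1$, both $\chi\sigma$ and $(1-\chi)\sigma$ are strongly positive. Hence
$$T(\chi\sigma)=0.\tag{2}$$

Let $A$ be the Zariski closure of $\operatorname{supp}T$, and let $Z$ be an irreducible component of $A$. Take $Z^0$ as in the hypothesis, or $Z^0=Z_{\rm reg}$ if $\dim Z<p$, and remove from it the other components of $A$. Since $\operatorname{supp}T$ is Zariski dense in $A$, it contains a point $x\in Z^0$. Choose a coordinate polydisc $D$ centred at $x$ with
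$$A\cap D=Z^0\cap D=\{z_1=\dots=z_c=0\},\qquad c\ge0.$$
We show that $T=0$ on $D$, which contradicts $x\in\operatorname{supp}T$.

*Claim. If a test $(p,p)$-form $\psi$ on $D$ pulls back to zero on $Z\cap D$, then $T(\psi)=0$.*

On $D$, the coefficients of $T$ are measures supported on $Z$. So $T$ kills forms whose coefficients vanish on $Z$. For $j\le c$ and a test $(p-1,p-1)$-form $\eta$ on $D$, this gives
$$0=T\big(i\partial\bar\partial(|z_j|^2\eta)\big)=T(i\,dz_j\wedge d\bar z_j\wedge\eta).$$
If $\eta$ is strongly positive, the Hermitian form $(\alpha,\beta)\mapsto T(i\alpha\wedge\bar\beta\wedge\eta)$ on smooth $(1,0)$-forms is positive semidefinite. By Cauchy–Schwarz, $dz_j$ lies in its kernel. Such $\eta$ span all test $(p-1,p-1)$-forms, so $T$ kills every monomial containing $dz_j$ or $d\bar z_j$ with $j\le c$. The remaining monomials of $\psi$ have coefficients vanishing on $Z$. This proves the claim.

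If $\dim Z<p$, the claim already gives $T=0$ on $D$.

Otherwise, let $\psi$ be any real test $(p,p)$-form on $D$. Choose cutoff functions $\chi,\chi'$ on $D$, with $\chi=1$ on $\operatorname{supp}\psi$ and $\chi'=1$ on $\operatorname{supp}\chi$. Since $\sigma|_{Z^0}\gg0$, the forms
$$\psi_\pm=(N\chi\sigma\pm\psi)|_{Z\cap D}$$
are strongly positive for large $N$. Let $\rho:D\to Z\cap D$ be the coordinate projection. By (2) and the claim,
$$\pm T(\psi)=T(N\chi\sigma\pm\psi)=T(\chi'\rho^*\psi_\pm)\ge0 .$$
Thus $T(\psi)=0$. ∎

## 3. Infinitesimal geometry of conics

Let $\mathcal H$ be the variety of smooth conics in $\mathbb P^3$. It is smooth of dimension $8$, and $T_C\mathcal H=H^0(C,N_C)$, where $N_C$ is the normal bundle.

A conic $C$ is the complete intersection of a plane $H$ and a quadric. Identifying $C$ with $\mathbb P^1$, we get
$$N_C\cong\mathcal O(2)\oplus\mathcal O(4),\qquad N_{C/H}=\mathcal O(4).$$
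In an affine coordinate $t$, a tangent vector is therefore a pair $(a,b)$ of polynomials with $\deg a\le2$ and $\deg b\le4$. The subspace
$$K_C=H^0(N_{C/H})=\{(0,b)\}$$
is the kernel of the differential of the map that sends a conic to its plane.

Consider the wedge product
$$w:\textstyle\bigwedge^2T_C\mathcal H\to H^0(\det N_C),\qquad w\big((a,b)\wedge(a',b')\big)=ab'-a'b .$$
Call a subspace $S\subseteq T_C\mathcal H$ of dimension at least two **good** if $w$ is injective on $\bigwedge^2S$. This is a Zariski open condition, and it passes to subspaces of dimension at least two.

Let $\pi_{\mathcal H}:\mathcal C\to\mathcal H$ be the universal conic and $e_{\mathcal H}:\mathcal C\to\mathbb P^3$ the evaluation map. With $\omega_{FS}$ the Fubini–Study form in the hyperplane class, put
$$\sigma_{\mathcal H}=(\pi_{\mathcal H})_*\,e_{\mathcal H}^*\,\omega_{FS}^3 .$$

**Lemma 3.1.** *If $S\subseteq T_C\mathcal H$ is good, then $\sigma_{\mathcal H}|_S\gg0$.*

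*Proof.* Let $\alpha_t,\beta_t\in S^*$ be the linear forms $(a,b)\mapsto a(t)$ and $(a,b)\mapsto b(t)$. Write
$$\gamma(t)=\alpha_t\wedge\beta_t=\sum_{j=0}^6\gamma_jt^j .$$
The $\gamma_j$ are the components of $w$ on $\bigwedge^2S$. Since $S$ is good, they span $\bigwedge^2S^*$.

At the point $(C,t)\in\mathcal C$, the differential of $e_{\mathcal H}$ maps the vertical tangent line isomorphically onto the tangent line of $C$. On the quotients it induces the evaluation $H^0(N_C)\to N_{C,t}$. Since $\omega_{FS}^3$ is a volume form, we obtain
$$\sigma_{\mathcal H}|_S=\int_{\mathbb C}\gamma(t)\wedge\overline{\gamma(t)}\;d\nu(t),$$
where the measure $\nu$ has a smooth, strictly positive density. The integrand equals $i\alpha_t\wedge\bar\alpha_t\wedge i\beta_t\wedge\bar\beta_t$, so it is strongly positive.

Suppose that $\sigma_{\mathcal H}|_S$ is not interior to the strongly positive cone. Then some nonzero real linear functional $\tau$ is nonnegative on the cone and vanishes on $\sigma_{\mathcal H}|_S$. Extending $\tau$ complex linearly, we get
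$$0=\tau\big(\gamma(t)\wedge\overline{\gamma(t)}\big)=\sum_{j,l}t^j\,\bar t^{\,l}\,\tau(\gamma_j\wedge\bar\gamma_l)\qquad\text{for all }t\in\mathbb C.$$
Hence every $\tau(\gamma_j\wedge\bar\gamma_l)$ vanishes. The forms $\gamma_j\wedge\bar\gamma_l$ span all $(2,2)$-forms on $S$, so $\tau=0$, a contradiction. ∎

Define two subsets of the $16$-dimensional Grassmannian $\mathrm{Gr}(4,T_C\mathcal H)$:

- $B_1(C)$ consists of the subspaces that are not good.
- $B_2(C)$ consists of the subspaces containing a two-dimensional subspace $\Pi$ that is not good and is not contained in $K_C$.

As $C$ varies, these form constructible subsets $B_1,B_2$ of the Grassmann bundle $\mathrm{Gr}(4,T\mathcal H)$.

**Lemma 3.2.** *$B_1(C)$ has codimension at least $2$, and $B_2(C)$ has codimension at least $3$.*

*Proof.* The set $B_1(C)$ is closed. Every hypersurface in a Grassmannian is ample, so it meets every complete curve. It therefore suffices to find a complete curve of good subspaces.

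For $[\lambda:\mu]\in\mathbb P^1$, take the span of
$$v_1=(1,-t),\quad v_2=(t,0),\quad v_3=(t^2,t^3),\quad v_4=\big(0,(\lambda+\mu t)(1+t^3)\big).$$
These subspaces form a line in the Grassmannian. We have
$$w(v_1\wedge v_2)=t^2,\qquad w(v_1\wedge v_3)=2t^3,\qquad w(v_2\wedge v_3)=t^4 .$$
Modulo the span of $t^2,t^3,t^4$,
$$w(v_1\wedge v_4)\equiv\lambda+\mu t,\qquad w(v_2\wedge v_4)\equiv\lambda t+\mu t^5,\qquad w(v_3\wedge v_4)\equiv\lambda t^5+\mu t^6 .$$
These three polynomials are linearly independent whenever $(\lambda,\mu)\neq(0,0)$. So every subspace on the line is good.

Now let $\Pi$ be as in the definition of $B_2(C)$. Its sections generate a subsheaf of $N_C$ of rank one, whose saturation is a line bundle $\mathcal O(d)$. Since $\dim\Pi=2$, we have $d\ge1$. Since $\Pi\not\subseteq K_C$, the projection $\mathcal O(d)\to\mathcal O(2)$ is nonzero, so $d\le2$.

- If $d=1$, the inclusion $\mathcal O(1)\to N_C$ depends, up to scale, on $2+4-1=5$ parameters. It determines $\Pi$.
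- If $d=2$, the inclusion depends on $1+3-1=3$ parameters, and the choice of $\Pi\subset H^0(\mathcal O(2))$ on two more.

The four-dimensional subspaces containing a given $\Pi$ form a $\mathrm{Gr}(2,6)$, of dimension $8$. Hence $\dim B_2(C)\le5+8=13$. ∎

## 4. A compact family of conics

Write $\mathbb P^3$ as the space of lines in $W=\mathbb C^4$. Let $\mathbb P^9$ be the space of lines in $\operatorname{Sym}^2W$. We view an element $q\in\operatorname{Sym}^2W$ as a quadratic form on $W^*$, or as a symmetric map $W^*\to W$.

Let $\Sigma_j\subset\mathbb P^9$ be the locus of rank at most $j$. Then
$$\dim\Sigma_1=3,\qquad\dim\Sigma_2=6,\qquad\dim\Sigma_3=8,$$
and each $\Sigma_j\setminus\Sigma_{j-1}$ is a single $GL(W)$-orbit.

A form $q$ of rank three is a nondegenerate element of $\operatorname{Sym}^2(\operatorname{im}q)$. Its inverse defines a smooth conic $C_q$ in the plane $\mathbb P(\operatorname{im}q)$. This conic is characterized by the property that $q(u)=0$ exactly when the plane $\{u=0\}$ is tangent to it or contains it. We thus identify
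$$\Sigma_3\setminus\Sigma_2=\mathcal H .$$
A form $q$ of rank two determines a line $\ell_q=\mathbb P(\operatorname{im}q)$.

Choose four general cubic forms $g=(g_1,\dots,g_4)$ on $\mathbb P^9$, and put
$$Y=\Sigma_3\cap\{g=0\}.$$
Since $\dim\Sigma_1=3$, we have $Y\cap\Sigma_1=\emptyset$. By Bertini's theorem, $Y\cap\mathcal H$ and $Y\cap\Sigma_2$ are transverse intersections, smooth of pure dimensions $4$ and $2$.

**Lemma 4.1.** *Let $R\subset\mathbb P^9$ be a smooth locally closed subvariety of dimension $s\ge4$. Let $B\subseteq\mathrm{Gr}(s-4,TR)$ be constructible, with codimension at least $c$ in every fibre. For general $g$, the set of points of $R\cap\{g=0\}$ at which the tangent space of this intersection belongs to $B$ has dimension at most $s-4-c$.*

*Proof.* Cubic forms realize all $1$-jets at any point $x\in R$. So the condition $g(x)=0$ has codimension $4$, and under this condition $dg_x:T_xR\to\mathbb C^4$ is an arbitrary linear map. The map sending a surjective linear map to its kernel is a fibre bundle over the Grassmannian. The further condition that $dg_x$ be surjective with kernel in $B$ therefore has codimension at least $c$.

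Let $x$ vary. The resulting set of pairs $(x,g)$ has dimension at most $s-4-c$ plus the dimension of the space of all $g$. Its fibre over a general $g$ has dimension at most $s-4-c$. For general $g$ the intersection is everywhere transverse, so this fibre is the set in question. ∎

**Lemma 4.2.** *For general $g$ and every plane $H\subset\mathbb P^3$, the set $\{C\in Y\cap\mathcal H: C\subset H\}$ has dimension at most one.*

*Proof.* The conics in $H$ lie in a linear subspace $\mathbb P^5_H\subset\mathbb P^9$. Suppose that $\mathbb P^5_H\cap\{g=0\}$ has dimension at least two. Then some $g_j$ vanishes on a positive-dimensional irreducible component of $\mathbb P^5_H\cap\{g_1=\dots=g_{j-1}=0\}$.

Any four distinct points impose independent conditions on cubics. So for fixed $H$, this happens only for $g$ in a set of codimension at least four. The planes $H$ depend on three parameters, so for general $g$ it happens for no $H$. ∎

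**Proposition 4.3.** *For general $g$, every irreducible subvariety $Z\subseteq Y$ of dimension at least two satisfies one of the following.*

1. *$Z\not\subseteq\Sigma_2$, and $T_CZ$ is good for all $C$ in a nonempty Zariski open subset of $Z_{\rm reg}\cap\mathcal H$.*
2. *$Z\subseteq\Sigma_2$, $\dim Z=2$, and the lines $\ell_q$, $q\in Z$, cover $\mathbb P^3$.*

*Proof.* Apply Lemmas 3.2 and 4.1 with $R=\mathcal H$. For general $g$, the sets
$$Y_j=\{C\in Y\cap\mathcal H:T_CY\in B_j(C)\}$$
satisfy $\dim Y_1\le2$ and $\dim Y_2\le1$.

Suppose $Z\not\subseteq\Sigma_2$ and $\dim Z\ge3$. A general $C\in Z$ lies outside $Y_1$. Then $T_CY$ is good, and so is $T_CZ$.

Suppose $Z\not\subseteq\Sigma_2$ and $\dim Z=2$. If the first alternative fails, then by openness $T_CZ$ is good at no point of $Z_{\rm reg}\cap\mathcal H$. A general $C\in Z$ lies outside $Y_2$, so $T_CZ\subseteq K_C$. The map sending a conic to its plane then has zero differential on a dense open subset of $Z$, and hence is constant on $Z\cap\mathcal H$. This contradicts Lemma 4.2.

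Finally, suppose $Z\subseteq\Sigma_2$. Then $Z$ is a component of the smooth surface $Y\cap\Sigma_2$. Put $R=\Sigma_2\setminus\Sigma_1$. The equivariant map $q\mapsto\ell_q$ from $R$ to the Grassmannian of lines is a submersion, so $T_qR\to H^0(N_{\ell_q})$ is surjective.

The two-dimensional subspaces of $T_qR$ whose image generates $N_{\ell_q}$ at some point therefore form a nonempty Zariski open set. Apply Lemma 4.1 to the complement, with $s=6$ and $c=1$. For general $g$, every component $Z$ of $Y\cap\Sigma_2$ has a point whose tangent plane lies in this open set. The evaluation map from the family of lines over $Z$ to $\mathbb P^3$ is then a submersion somewhere. Being proper, it is surjective. ∎

## 5. The vector bundle

We now pass to a smooth finite cover of $Y$ on which the family is the projectivization of a vector bundle. We use the following result.

**Theorem (Kresch–Vistoli [KV, Theorem 2.1]).** *Let $\mathcal Y$ be a smooth separated Deligne–Mumford stack of finite type over $\mathbb C$. Suppose it is a quotient stack with quasi-projective coarse moduli space. Then $\mathcal Y$ has a finite flat cover by a smooth quasi-projective scheme.*

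For a vector bundle $F$, we write $\mathbb P(F)$ for the bundle of one-dimensional quotients.

**Proposition 5.1.** *For general $g$ there exist a smooth connected projective fourfold $X$, a finite morphism $f:X\to Y$, a rank two bundle $F$ on $X$, and a morphism $e:\mathbb P(F)\to\mathbb P^3$, with the following properties.*

1. *$e^*\mathcal O(1)\cong\mathcal O_{\mathbb P(F)}(2)$ and $f^*\mathcal O(1)\cong(\det F)^{2}$.*
2. *If $f(x)$ has rank three, $e$ maps $\mathbb P(F_x)$ isomorphically onto $C_{f(x)}$.*
3. *If $f(x)$ has rank two, $e$ maps $\mathbb P(F_x)$ onto $\ell_{f(x)}$.*

*In particular, $F$ is nef and $\det F$ is ample.*

*Proof.* **Degree two maps.** Let $Q=\operatorname{Sym}^2\mathbb C^2$ be the space of binary quadratic forms. The discriminant is a nondegenerate quadratic form on $Q$, whose isotropic vectors are the squares.

An element $\phi\in W\otimes Q$ is a quadruple of binary quadratic forms. Let $L_\phi\subseteq Q$ be their span, and define $q_\phi\in\operatorname{Sym}^2W$ by
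$$q_\phi(u)=\operatorname{disc}(u\circ\phi),\qquad u\in W^* .$$
The rank of $q_\phi$ is the rank of the discriminant restricted to $L_\phi$. Every form of rank at most three arises in this way.

Let $U\subset W\otimes Q$ be the open set of quadruples with no common zero on $\mathbb P^1$. The two-dimensional subspaces of $Q$ on which the discriminant is degenerate are exactly those with a common linear factor. Hence
$$\phi\in U\iff\operatorname{rk}q_\phi\ge2,$$
and $q_\phi=0$ exactly when all four forms are multiples of one square. In particular, $\kappa(\phi)=[q_\phi]$ defines a surjective morphism $\kappa:U\to\Sigma_3\setminus\Sigma_1$.

Each $\phi\in U$ defines a degree two map $\mathbb P^1\to\mathbb P^3$, whose image spans $\mathbb P(\operatorname{im}q_\phi)$. If $q_\phi$ has rank three, this map is an isomorphism onto a conic. By the tangency characterization, that conic is $C_{q_\phi}$. If $q_\phi$ has rank two, the map is a double cover of $\ell_{q_\phi}$.

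**The quotient.** Let $SL_2$ act on the space $\mathbb P^{11}$ of lines in $W\otimes Q$. The weights of $Q$ are $2,0,-2$. By the Hilbert–Mumford criterion, $[\phi]$ is stable exactly when $\phi\in U$, and semistable exactly when $q_\phi\ne0$.

The coefficients of $q_\phi$ are thus invariants of the same degree with no common zero on the semistable locus. They define a finite morphism
$$\bar\kappa:\mathbb P^{11}/\!/SL_2\to\Sigma_3 .$$
The preimage of $\Sigma_3\setminus\Sigma_1$ is the geometric quotient of the stable locus, on which $SL_2$ acts properly [MFK, Chapters 1 and 2]. Since $\mathbb C^*\times SL_2\to GL_2$ is an isogeny, $GL_2$ acts properly on $U$, with the same geometric quotient.

Now put
$$\mathcal Y=[\kappa^{-1}(Y)/GL_2].$$
By Bertini's theorem on $U$, the scheme $\kappa^{-1}(Y)$ is smooth of pure dimension $12-4=8$ for general $g$. So $\mathcal Y$ is a smooth separated Deligne–Mumford quotient stack of dimension four. Because $Y\cap\Sigma_1=\emptyset$, its coarse moduli space is all of $\bar\kappa^{-1}(Y)$, which is projective and finite over $Y$.

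**The cover.** Let $X$ be a connected component of a Kresch–Vistoli cover of $\mathcal Y$. The induced map $f:X\to Y$ is proper and quasi-finite, hence finite. Thus $X$ is a smooth projective fourfold.

The morphism $X\to[U/GL_2]$ amounts to a rank two bundle $F$ together with a section $\phi\in W\otimes H^0(X,\operatorname{Sym}^2F)$ that lies in $U$ at every point. This gives four sections of $\mathcal O_{\mathbb P(F)}(2)$ with no common zero, and they define $e$. The map $f$ is defined by the nowhere vanishing section $q_\phi$ of $\operatorname{Sym}^2W\otimes(\det F)^2$. This proves the first property. The other two follow from the description of degree two maps above. ∎

**Theorem 5.2.** *Let $X$ and $F$ be as in Proposition 5.1, with $g$ general, and write $c_j=c_j(F)$. Then*
$$c_2\cdot(c_1^2-c_2)=0,\qquad c_2\cdot c_1^2=\tfrac12c_1^4>0,$$
*and the class $c_1^2-c_2$ contains a smooth closed form $\gg0$.*

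*Proof.* Let $\pi:\mathbb P(F)\to X$ be the projection, and let $\xi=c_1(\mathcal O_{\mathbb P(F)}(1))$. We work in real cohomology. The relation $\xi^2-\pi^*c_1\,\xi+\pi^*c_2=0$ gives
$$\pi_*\xi^3=c_1^2-c_2,\qquad\pi_*\xi^4=c_1^3-2c_1c_2 .$$
Since $2\xi$ is pulled back from $\mathbb P^3$, we have $\xi^4=0$. Hence $c_1^2c_2=\frac12c_1^4$, which is positive because $\det F$ is ample. Moreover,
$$c_2\cdot(c_1^2-c_2)=\int_{\mathbb P(F)}\pi^*c_2\;\xi^3=\int_{\mathbb P(F)}(\pi^*c_1-\xi)\,\xi^4=0 .$$

The form
$$\sigma=\pi_*e^*\omega_{FS}^3$$
is smooth, closed and strongly positive, and it represents $8(c_1^2-c_2)$. Over $f^{-1}(\mathcal H)$, the family $\mathbb P(F)$ is the pullback of the universal conic. So $\sigma=f^*\sigma_{\mathcal H}$ there.

We check the hypothesis of Proposition 2.1. Let $Z'\subseteq X$ be irreducible of dimension at least two. Since $f$ is finite, $Z=f(Z')$ has the same dimension, and Proposition 4.3 applies to $Z$.

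In the first alternative, generic smoothness gives a nonempty Zariski open subset of $Z'_{\rm reg}$ on which $df$ maps $T_xZ'$ isomorphically onto the good subspace $T_{f(x)}Z$. By Lemma 3.1, $\sigma|_{Z'}\gg0$ on this subset.

In the second alternative, $Z'$ is a surface and $e$ maps the irreducible threefold $\pi^{-1}(Z')$ onto $\mathbb P^3$. This map is étale on a nonempty Zariski open subset of $\pi^{-1}(Z'_{\rm reg})$. The image of that subset in $Z'_{\rm reg}$ is Zariski open. There $\sigma|_{Z'}$ is a strictly positive volume form, that is, $\sigma|_{Z'}\gg0$.

Proposition 2.1 now gives a form $\frac18(\sigma+i\partial\bar\partial u)\gg0$ in the class $c_1^2-c_2$. ∎

## 6. Proofs of Theorems A and B

The following lemma takes us from nef bundles to ample ones.

**Lemma 6.1.** *Let $V$ be a nef bundle of rank $r\ge k$ on a smooth projective $n$-fold $Z$. Let $\Phi$ be a smooth closed strongly positive $(n-k,n-k)$-form with rational algebraic class, such that $\int_Zc_k(V)\wedge\Phi<0$.*

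*Then there exist a finite surjective morphism $h:Z'\to Z$ with $Z'$ smooth and projective, a line bundle $L$ such that $V'=h^*V\otimes L$ is ample, and a smooth closed form $\Omega\gg0$ on $Z'$ with rational algebraic class, such that $\int_{Z'}c_k(V')\wedge\Omega<0$.*

*Proof.* Fix an ample line bundle $A$ on $Z$. For every $m\ge1$, the Bloch–Gieseker covering theorem [La, Theorem 4.1.10] gives a finite surjective $h:Z'\to Z$, with $Z'$ smooth and projective, and a line bundle $L$ with $L^m\cong h^*A$. Then $L$ is ample, so $V'=h^*V\otimes L$ is ample. We have
$$\frac1{\deg h}\int_{Z'}c_k(V')\wedge h^*\Phi=\sum_{j=0}^k\binom{r-j}{k-j}\,m^{\,j-k}\int_Zc_j(V)\,c_1(A)^{k-j}\wedge\Phi .$$
As $m\to\infty$, the right side tends to $\int_Zc_k(V)\wedge\Phi<0$. Fix $m$ so that it is negative.

Let $\omega'$ be a Kähler form in $c_1(L)$. For small rational $\delta>0$, the form $\Omega=h^*\Phi+\delta\,\omega'^{\,n-k}$ has the required properties. ∎

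**Proof of Theorem A.** Take $X$ and $F$ from Theorem 5.2, a closed form $\sigma'\gg0$ in the class $c_1^2-c_2$, and a Kähler form $\omega$ in $c_1$. Since $X$ is compact,
$$\Phi=\sigma'-\varepsilon\,\omega^2\gg0$$
for small rational $\varepsilon>0$. Its class $(1-\varepsilon)c_1^2-c_2$ is rational algebraic, and
$$\int_Xc_2(F)\wedge\Phi=-\frac\varepsilon2\,c_1^4<0.\tag{3}$$
Apply Lemma 6.1 with $V=F$ and $k=2$. ∎

**Proof of Theorem B.** Assume (e). Then (b) holds: for $k=1$ because $\det E$ is ample, for $k=n$ by (1), and for $k=n-1$ by the main theorem of [Xi]. That theorem states that a nonzero Schur class of bidegree $(n-1,n-1)$ of an ample bundle contains a smooth strictly positive form. Clearly (b) implies (a).

Statement (d) is trivial for $k=n$, and follows from Kodaira's embedding theorem for $k=1$. For $k=n-1$, the class pairs positively with every ample divisor, so it is pseudoeffective by Kleiman's duality. Statements (b) and (d) together imply (c).

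Now assume that (e) fails, so $2\le k\le n-2$. With $X,F,\Phi$ as in (3), put
$$Z=X\times(\mathbb P^1)^{k-2}\times\mathbb P^{\,n-k-2},\qquad V=F\oplus L_1\oplus\dots\oplus L_{k-2}\oplus\mathcal O^{\oplus(r-k)} .$$
Here $L_j$ is $\mathcal O(1)$ on the $j$-th factor $\mathbb P^1$, and pullbacks are understood. The bundle $V$ is nef of rank $r$, and
$$c_k(V)=c_2(F)\,c_1(L_1)\cdots c_1(L_{k-2}).$$
Let $\eta$ be the Fubini–Study form of the last factor. The form $\Phi\wedge\eta^{n-k-2}$ is closed and strongly positive, has rational algebraic class, and satisfies
$$\int_Zc_k(V)\wedge\Phi\wedge\eta^{n-k-2}=\int_Xc_2(F)\wedge\Phi<0 .$$

Lemma 6.1 gives an ample bundle $V'$ of rank $r$ on a smooth projective $n$-fold, and a closed $(n-k,n-k)$-form $\Omega\gg0$ with rational algebraic class, such that $\int c_k(V')\wedge\Omega<0$. Hence (a), (b) and (c) fail.

By (1), the class of $\Omega$ is not pseudoeffective, so (d) fails in degree $n-k$. Running the same construction with both $k$ and $r$ replaced by $n-k$ shows that (d) fails in degree $k$. ∎

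## 7. Further consequences

**Corollary 7.1.** *There is an ample bundle of rank three on a smooth projective fivefold which has a nonzero holomorphic section and whose top Chern class contains no closed positive current. In particular, Andersson's current $M_3$ is not positive for any Hermitian metric. So the curvature hypothesis in [An, Theorem 1.2] cannot be replaced by ampleness.*

*Proof.* For $(n,r,k)=(5,3,3)$, the bundle constructed in the proof of Theorem B is a direct sum $E'\oplus L'$ of ample bundles of ranks two and one. Replace $L'$ by a power that has a nonzero section. This multiplies the third Chern class by a positive integer. ∎

The next corollary gives a cohomological obstruction to Griffiths positivity of an ample bundle, and it survives all finite covers.

**Corollary 7.2.** *Let $X$ and $E$ be as in Theorem A. Let $h:X'\to X$ be generically finite and surjective, with $X'$ smooth and projective. Then no Griffiths semipositive bundle on $X'$, of any rank, has second Chern class equal to a positive multiple of $h^*c_2(E)$.*

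*Proof.* The second Chern form of a Griffiths semipositive bundle is weakly positive [Gr, Fa]. It therefore pairs nonnegatively with the strongly positive form $h^*\Omega$, whereas $h^*c_2(E)$ pairs negatively with it. ∎

**Corollary 7.3.** *There is a smooth subvariety of codimension two in a smooth projective sixfold whose normal bundle is ample and whose self-intersection class is not pseudoeffective.*

*Proof.* Take the zero section in the projective completion of the total space of $E$. Its normal bundle is $E$, and its self-intersection pushes forward to $c_2(E)$ on $X$. Pushforward preserves pseudoeffectivity. ∎

**Scope.** Xiao's conjecture also has a variant that assumes Griffiths positivity in place of ampleness. By Corollary 7.2 our bundle is not Griffiths positive, and we do not decide that variant. The surfaces we average have only a one-parameter family of tangent planes at a general point, so they do not contradict Voisin's conjecture that very moving subvarieties have big classes [Vo]. All classes in our examples are algebraic, so the ordinary Hodge conjecture is unaffected.
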